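# The scaling limit of the corrector on supercritical percolation clusters, with the sharp rate of normal approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mourrat and Nolen identified the scaling limit of the corrector for a class of uniformly elliptic i.i.d. conductances in dimension $d\ge3$. We prove the scaling limit on the infinite cluster of supercritical bond percolation, for all $d\ge2$ and throughout the supercritical phase. The limit is Gaussian, as Berger and Biskup conjectured, but it is never a Gaussian free field. We obtain the rate $\varepsilon^{d/2}$ for normal approximation, which removes a logarithm from the known bound even under uniform ellipticity. This rate cannot be improved in general.

## 1. Results

Let $d\ge2$ and $\lambda\in(0,1]$. The edges of $\mathbb Z^d$ carry i.i.d. conductances $a_e$, not almost surely constant, with
$$a_e\in\{0\}\cup[\lambda,1],\qquad \mathfrak p:=\mathbb P(a_e>0)>p_c(d).$$
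This covers Bernoulli percolation and, after scaling, every nonconstant uniformly elliptic law. Let $\mathcal C$ be the infinite cluster and $\theta=\mathbb P(0\in\mathcal C)$.

Let $\psi:\mathcal C\to\mathbb R^d$ be the $a$-harmonic map such that $\psi(x)-x$ is sublinear. Let $\pi x$ be the point of $\mathcal C$ nearest to $x$, with ties broken lexicographically. Lattice distances are taken in the sup norm. The corrector is
$$\chi(x)=\psi(\pi x)-x,\qquad x\in\mathbb Z^d .$$
For $d\ge3$ we take its stationary centred version (see §4.2) and set $c_0=\mathbb E[\chi(0)\mid 0\in\mathcal C]$. For $d=2$ we take $\chi(0)=0$ and $c_0=0$. For $\varepsilon\le1/2$ define
$$\Phi_\varepsilon(y)=\varepsilon^{1-d/2}\chi(\lfloor y/\varepsilon\rfloor),\qquad 
\Phi^{\mathcal C}_\varepsilon(y)=\varepsilon^{1-d/2}\big((\chi-c_0)\mathbf 1_{\mathcal C}\big)(\lfloor y/\varepsilon\rfloor).$$

Test functions are $\eta\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, and $\Phi(\eta)=\int\Phi\cdot\eta$. For $d=2$ we require $\int\eta=0$ and regard fields modulo constants. That is, we identify $\Phi$ with $\Phi-\int\omega\Phi$, for a fixed $\omega\in C_c^\infty$ of integral one.

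Put $\mu_\varepsilon=|\log\varepsilon|^{1/2}$ if $d=2$ and $\mu_\varepsilon=1$ otherwise. For a centred random variable $X$, let $d_W(X)$ and $d_K(X)$ be the Wasserstein and Kolmogorov distances from $X/\|X\|_2$ to a standard Gaussian $N$.

### Previous results

*Uniformly elliptic coefficients.*

- Mourrat and Nolen [MN], building on [MO], proved convergence to a Gaussian field for $d\ge3$ and conductances that are smooth functions of Gaussians. Their rate is $d_W\lesssim\varepsilon^{d/2}|\log\varepsilon|$.
- Duerinckx, Gloria and Otto [DGO] treated all uniformly elliptic i.i.d. laws and all $d\ge2$. For the homogenization commutator, which determines the fluctuations of the corrector, they obtained $d_W+d_K\lesssim\varepsilon^{d/2}|\log\varepsilon|$ and convergence of the variance at rate $\varepsilon\mu_\varepsilon$.
- Continuum scaling limits are proved in [AKM, GO, DO, DFG]. The normal approximation bounds of [DO, DFG] for integrable correlations also contain the logarithm.
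- Gu and Mourrat [GM] showed, by an expansion at small contrast, that the limit need not be a Gaussian free field (GFF).

*Degenerate coefficients.*

- Berger and Biskup [BB, Conjecture 5] conjectured that the corrector on the percolation cluster scales to a GFF.
- Armstrong and Dario [AD] proved large-scale regularity on the cluster, and Dario [Da] proved moment bounds of optimal order for the corrector.
- Gloria and Qi [GQ] recently proved moment bounds for positive conductances under moment conditions.

I know of no earlier central limit theorem for the corrector on a percolation cluster.

### New results

We will define a constant $\bar a>0$ (§2) and a nonnegative quadratic form $Q$ on $d\times d$ matrices (§6). Let $\Psi$ be the centred Gaussian field with
$$\operatorname{Var}\Psi(\eta)=\sigma(\eta)^2:=\bar a^{-2}\int_{\mathbb R^d}Q\big[\nabla(-\Delta)^{-1}\eta\big].$$

**Theorem 1 (scaling limit).** For every $\alpha<1-d/2$, we have $\Phi_\varepsilon\to\Psi$ and $\Phi_\varepsilon^{\mathcal C}\to\theta\Psi$ in law in the separable local Hölder space $C^\alpha_{\rm loc}$. This holds under $\mathbb P$ and under $\mathbb P(\,\cdot\mid0\in\mathcal C)$. Moreover $\sigma(\xi\eta_0)>0$ for every $\xi\in\mathbb R^d\setminus\{0\}$ and every nonzero scalar test function $\eta_0$.

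**Theorem 2 (sharp rate).**

(a) We have $\big|\|\Phi_\varepsilon(\eta)\|_2-\sigma(\eta)\big|\le C_\eta\,\varepsilon\mu_\varepsilon$. If $\sigma(\eta)>0$, then for small $\varepsilon$,
$$d_W(\Phi_\varepsilon(\eta))+d_K(\Phi_\varepsilon(\eta))\le C_\eta\,\varepsilon^{d/2}.$$

(b) For each $d\ge2$ there are a uniformly elliptic law, a test function $\eta$ and $c>0$ for which both distances are at least $c\,\varepsilon^{d/2}$ for all small $\varepsilon$.

**Theorem 3 (the limit is never a free field).** Let $\xi\in\mathbb R^d$ satisfy $0<|\xi_i|<|\xi_j|$ for some $i,j$. For every law considered here, $\xi\cdot\Psi$ is not the GFF of any constant-coefficient elliptic operator $-\nabla\cdot B\nabla$.

The main step is an exact formula for the effect of resampling two edges, which allows the cluster to change. Its leading terms are singular integrals. We estimate them as operators, since summing the absolute values of their kernels is what produces the logarithm.

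## 2. Notation and quoted facts

An edge $e=\{x,x+\mathbf e_i\}$ has base point $\underline e=x$. Distances between edges are distances between base points. We identify functions on edges with vector fields and write $\langle g,h\rangle=\sum_eg(e)h(e)$. Let $\nabla$ be the forward gradient, $\nabla^*$ its adjoint, and $\Lambda=\nabla^*\nabla$.

We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm, $|\cdot|_r$ for the $\ell^r$ norm, and
$$\|h\|_{r,q}=\Big(\sum_e\|h(e)\|_q^r\Big)^{1/r},\qquad \gamma(e,f)=(1+|e-f|)^{-2d}.$$
Implicit constants depend on $d,\lambda,\mathfrak p$ and the exponents. In §7 and §8 they may also depend on the test function.

Let $b_e=a_e$ if both endpoints of $e$ lie in $\mathcal C$, and $b_e=0$ otherwise. A function $u$ on $\mathcal C$ is extended to $\mathbb Z^d$ as $u\circ\pi$. We put $\nabla^\circ u=\mathbf 1_{b>0}\nabla u$. Harmonic means $\nabla^*b\nabla u=0$.

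We use two sets of facts about the model.

**(A) Geometry** ([Gr, Ch. 8], [AP], [Ba]). The variable $|\pi0|$ has all moments. So does the diameter of the cluster of $0$, on the event that this cluster is finite. The graph distance in $\mathcal C$ satisfies $\|\operatorname{dist}_{\mathcal C}(x,y)\mathbf 1_{x,y\in\mathcal C}\|_q\lesssim|x-y|$.

**(B) Regularity** ([AD, Theorem 2 and the consequences stated after it]). Almost surely there is a harmonic $\psi$, unique up to a constant, with $\max_{\mathcal C\cap B_R}|\psi(x)-x|=o(R)$. The field $\nabla^\circ\psi$ is stationary and has all moments. There is a random scale $\mathcal X$ with all moments such that, for $\mathcal X\le r\le R$ and $u$ harmonic in $\mathcal C\cap B_R$,
$$r^{-d}\sum_{B_r}|\nabla^\circ u|^2\lesssim R^{-d}\sum_{B_R}|\nabla^\circ u|^2 .$$
(The averages in [AD] are normalized by $|\mathcal C\cap B_r|$. This is comparable to $r^d$ beyond a scale with all moments [Ba], which we absorb into $\mathcal X$.)

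Let $\mathcal X(x)$ be the scale centred at $x$, and put $w(x)=(2+\mathcal X(x))^{-d/2}$. For every $R\ge1$ and every $u$ harmonic on $\mathcal C\cap\{|y-x|<R\}$, we get
$$w(x)^2|\nabla^\circ u(x)|^2\lesssim R^{-d}\sum_{|y-x|\le R}|\nabla^\circ u(y)|^2. \tag{1}$$
This is trivial for $R\le2+\mathcal X(x)$ and follows from (B) otherwise.

For each edge $e$, join the $\pi$-images of its endpoints by a shortest open path. Summing along these paths gives $\nabla u=P\nabla^\circ u$ for functions $u$ on $\mathcal C$, where $P(e,f)\in\{0,\pm1\}$. By (A), $\|P(e,f)\|_q\lesssim\gamma(e,f)$. In particular $\nabla\psi$ has all moments.

By (A) and Borel–Cantelli, $\max_{B_R}|\chi|=o(R)$. The ergodic theorem then gives $\mathbb E\nabla\chi=0$.

The flux $J^l=b\nabla\psi_l$ is divergence-free, and lattice symmetry gives $\mathbb EJ^l=\bar a\,\mathbf e_l$ for a constant $\bar a$. Testing $\nabla^*J^l=0$ with $\chi_l$ times a cutoff and using the ergodic theorem gives $\mathbb E[J^l\cdot\nabla\chi_l]=0$. Hence $\bar a=\mathbb E[J^l\cdot\nabla\psi_l]>0$.

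**Resampling.** Let $a'$ be an independent copy of $a$. A superscript $e$ means that $a_e$ is replaced by $a_e'$, and $\partial_eF=F^e-F$. The inequalities of Burkholder and Minkowski give, for $q\ge2$,
$$\|F-\mathbb EF\|_q\lesssim\|\partial F\|_{2,q}. \tag{2}$$

For a function of $(a,a_e')$, let $O^e_s$ be the averaging operator that keeps each $a_f$, $f\ne e$, with probability $s$, and otherwise replaces it by a fresh copy. Put $\mathcal N_e=\int_0^1O_s^e\,ds$. This is a contraction on each $L^q$. It multiplies Hoeffding components of degree $n$ in $(a_f)_{f\neq e}$ by $1/(n+1)$, so it is positive and injective on $L^2$.

For square-integrable $F(a)$ and $H(a)$ we have Chatterjee's identity [Ch], in the form
$$\operatorname{Cov}(H,F)=\tfrac12\sum_e\mathbb E[\partial_eH\,\mathcal N_e\partial_eF]. \tag{3}$$
Indeed, in terms of Hoeffding components, the edge $e$ contributes $\sum_{S\ni e}|S|^{-1}\mathbb E[H_SF_S]$ to the right side.

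## 3. An annealed Calderón–Zygmund estimate on the cluster

Let $\mathcal H$ be the Hilbert space of functions on $\mathcal C$, modulo constants, with $\nabla^\circ u\in\ell^2$. For $h\in\ell^2$, put $T_0h=\nabla^\circ u$, where $u\in\mathcal H$ solves
$$\langle b\nabla u,\nabla\zeta\rangle=\langle h,\nabla^\circ\zeta\rangle\qquad(\zeta\in\mathcal H).$$
The operator $T_0$ is symmetric and has norm at most $1/\lambda$.

Set $T=PT_0P^*$. For finitely supported $g$ we then have $Tg=\nabla v$, where $v\in\mathcal H$ solves
$$\langle b\nabla v,\nabla\zeta\rangle=\langle g,\nabla\zeta\rangle\qquad(\zeta\in\mathcal H). \tag{4}$$
The kernel $T(e,f)$ is symmetric and stationary.

**Proposition 4.** Let $2\le r,q<\infty$. Every random field $h$ with almost surely finite support satisfies $\|Th\|_{r,q}\lesssim\|h\|_{r,4q}$. The field $h$ may be defined on any extension of the probability space.

Duerinckx and Otto [DO] introduced such estimates under uniform ellipticity. Our proof uses Lerner's stopping-time argument [Le].

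*Proof.* Let $\mathsf M$ be the maximal operator over cubes. We first show that, pathwise and for finitely supported $h,k$,
$$\sum_xw\,|T_0h|\,|k|\lesssim\sum_x\mathsf M(|h|^2)^{1/2}\,\mathsf M|k|. \tag{5}$$

Take a cube of side $2^n$ containing both supports, and consider its dyadic subcubes. For such a cube $I$ put
$$U_I=T_0(h\mathbf 1_{3I}),\qquad \alpha_I^2=|I|^{-1}\sum_{3I}|h|^2.$$
Select the maximal dyadic cubes $I'\subset I$ such that
$$\sum_{3I'}(|U_I|^2+|h|^2)>\Theta\,\alpha_I^2|I'|.$$
By the $\ell^2$ bound for $T_0$ and the weak $(1,1)$ bound for $\mathsf M$, they cover at most half of $I$ when $\Theta=\Theta(d,\lambda)$ is large. Outside them, $|U_I|^2\le\Theta\alpha_I^2$.

The parent of a selected cube $I'$ violates the selection inequality. Together with the $\ell^2$ bound for $U_{I'}$, this gives $\sum_{3I'}|U_I-U_{I'}|^2\lesssim\alpha_I^2|I'|$. The source of $U_I-U_{I'}$ vanishes on $3I'$, so (1) yields $w|U_I-U_{I'}|\lesssim\alpha_I$ on $I'$. Thus
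$$w|U_I|\mathbf 1_I\le C\alpha_I\mathbf 1_I+\sum_{I'}w|U_{I'}|\mathbf 1_{I'}.$$

Iterating from the initial cube bounds the left side of (5) by $C\sum_I\alpha_I\sum_I|k|$, where $I$ runs over the cubes produced. The sets $I\setminus\bigcup I'$ are disjoint and have at least $|I|/2$ points. This proves (5).

By the Fefferman–Stein inequality [FS], $\mathsf M$ is bounded on $\ell^r(L^q)$ for $1<r,q<\infty$. Taking expectations in (5) and using duality, we find that $wT_0$ is bounded on $\ell^r(L^q)$ for $r,q>2$. Hence so is $wT_0w$. Since this operator is symmetric, it is also bounded for $r=q=4/3$.

Every point $(1/r,1/q)\in(0,\frac12]^2$ lies on a segment from $(\frac34,\frac34)$ to a point of $(0,\frac12)^2$. Interpolation of mixed norms [BP] therefore shows that $wT_0w$ is bounded for all $r,q\in[2,\infty)$.

Finally, $T=(Pw^{-1})(wT_0w)(w^{-1}P^*)$. By the inequalities of Hölder and Young, each outer factor maps $\ell^r(L^{2q})$ to $\ell^r(L^q)$, for every $q$. ∎

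Taking $h=\delta_f$ gives
$$\sum_e\|T(e,f)\|_q^2\lesssim1. \tag{6}$$

## 4. Resampling edges

For a finitely supported deterministic family $g=(g^1,\dots,g^d)$ of edge fields, put
$$F(g)=\sum_l\langle g^l,\nabla\chi_l\rangle .$$
The estimates of this section can be proved one coordinate at a time. In the computations, $\psi$ therefore denotes one coordinate, $J=b\nabla\psi$, and $g$ is a single edge field.

### 4.1 One edge

When $e$ is resampled, there are two cases.

- **Case I:** $\mathcal C^e=\mathcal C$. Then $\pi^e=\pi$ and $b^e-b=\beta_e\delta_e$. Here $\beta_e=a_e'-a_e$ if both endpoints of $e$ are in $\mathcal C$, and $\beta_e=0$ otherwise.
- **Case II:** one of the two clusters is obtained from the other by attaching a finite piece $D$ through the single open edge $e$. We then set $\beta_e=0$.

Let $S_e=\{x:\pi^ex\ne\pi x\}$. This set is empty exactly in Case I. Let $R_e$ be the least integer such that $B_{R_e-1}(\underline e)$ contains the endpoints of $e$ and the points $x,\pi x,\pi^ex$ for all $x\in S_e$.

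If $x\in S_e$, its nearest point in the larger cluster lies in $D$. Hence
$$|x-\underline e|\le\max(|\pi x-x|,|\pi^ex-x|)+\operatorname{diam}D+1.$$
By (A) and a union bound, $R_e$ has all moments.

Define $\varrho:\mathcal C^e\to\mathcal C$ to be the identity on $\mathcal C^e\cap\mathcal C$, and to send $\mathcal C^e\setminus\mathcal C$ to the endpoint of $e$ in $\mathcal C$. Given an edge field $h$ and $x\in S_e$, let $\zeta_h(x)$ be the line integral of $h$ from $\pi x$ to $\varrho\pi^ex$, along the lattice path that adjusts the coordinates in order. Put $\zeta_h=0$ off $S_e$, and define $L_eh=\nabla\zeta_h$. Then
$$|L_e(e',e'')|\le2\cdot\mathbf 1\{|e'-e|\le R_e,\ |e''-e|\le R_e\}. \tag{7}$$
The matrix $L_e$ is determined by $S_e$ and the restrictions of $\pi,\pi^e$ to $S_e$.

**Lemma 5.** The variable $\tau_e=\beta_e/(1+\beta_eT(e,e))$ is well defined and has all moments. Let $h=\nabla\psi$, or let $h=T(\cdot,f)$ with no endpoint of $f$ in $S_e$. Then
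$$\partial_eh=L_eh-\tau_e\,h(e)\,T(\cdot,e). \tag{8}$$
With $p_e=\tau_e\nabla\psi(e)$, we also have
$$\partial_eJ=p_e\big(\delta_e-b\,T(\cdot,e)\big). \tag{9}$$

*Proof.* In Case II, let $u$ be $\psi$ or the potential of $T(\cdot,f)$. In the latter case the two poles are the same in both environments, so they lie in the smaller cluster. Extending the solution on the smaller cluster to $D$ by its value at the attachment point gives the solution on the larger cluster. Thus $u^e=u\circ\varrho$ on $\mathcal C^e$, up to a constant, which is (8). No current passes through $e$ or $D$, so $J^e=J$.

In Case I, $L_e=0$, and we claim that
$$h^e=h-\beta_eh^e(e)T(\cdot,e). \tag{10}$$
For $h=T(\cdot,f)$ this follows directly from (4). For $h=\nabla\psi$, let $u_e$ be the potential of $T(\cdot,e)$. It is bounded, because truncating it at its values at the two poles does not increase the functional it minimizes. The function $\psi^e+\beta_e\nabla\psi^e(e)u_e$ is $b$-harmonic, so uniqueness in (B) gives (10).

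Taking $h=T(\cdot,e)$ in (10) and evaluating at $e$ gives
$$(1+\beta_eT(e,e))(1-\beta_eT^e(e,e))=1.$$
Hence $\tau_e=\beta_e(1-\beta_eT^e(e,e))$, which has all moments by (6). Evaluating (10) at $e$ for general $h$ gives $\beta_eh^e(e)=\tau_eh(e)$. Both (8) and (9) follow. ∎

Let $g$ be finitely supported, possibly random. Put
$$V=Tg,\qquad \ell_e=L_e^*g-\tau_eV(e)\delta_e .$$
By (8),
$$\langle g,\partial_e\nabla\psi\rangle=\langle\ell_e,\nabla\psi\rangle=\langle L_e^*g,\nabla\psi\rangle-p_eV(e). \tag{11}$$
Define $G_q(e)=\|V(e)\|_{2q}+\sum_{e'}\gamma(e,e')\|g(e')\|_{2q}$. By (7), Hölder's inequality and Proposition 4, for $r,q\ge2$,
$$\|\ell_e(e')\|_q\lesssim\gamma(e,e')G_q(e),\qquad
\|\langle g,\partial_e\nabla\psi\rangle\|_{q/2}\lesssim G_q(e),\qquad 
|G_q|_r\lesssim\|g\|_{r,8q}. \tag{12}$$

### 4.2 Moment bounds

For deterministic $g$, (9) gives $\partial_e\langle g,J\rangle=p_e(g-T(bg))(e)$. Combining this with (2), (12) and Proposition 4, we obtain for $r,q\ge2$
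$$\|\partial F(g)\|_{r,q}\lesssim|g|_r,\qquad \|F(g)\|_q+\|\langle g,J-\mathbb EJ\rangle\|_q\lesssim|g|_2. \tag{13}$$
Thus $F$ extends continuously to $\ell^2$.

The extension vanishes on divergence-free fields. Indeed, $F$ vanishes on the unit circulations around plaquettes. These span a dense subspace of $\ker\nabla^*$, because an $\ell^2$ field that is both curl-free and divergence-free is zero.

For $d\ge3$, the field $\nabla\Lambda^{-1}\delta_x$ lies in $\ell^2$. Coordinatewise, $x\mapsto F(\nabla\Lambda^{-1}\delta_x)$ is stationary, centred, and has the same increments as $\chi$. This is the version of $\chi$ used in §1. Consequently, for finitely supported $\rho$, with zero sum if $d=2$,
$$\sum_x\rho(x)\cdot\chi(x)=F(\nabla\Lambda^{-1}\rho). \tag{14}$$

### 4.3 Two edges

Let $g$ be deterministic and finitely supported. Put $K(e,f)=\partial_e\partial_fF(g)$ for $e\ne f$, and $K(e,e)=0$. This kernel is symmetric.

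**Proposition 6.** For every random field $Z$ supported in a fixed finite set, on any extension of the probability space,
$$\sum_e\Big(\sum_f\|K(e,f)\|_4^2\Big)^2\lesssim|g|_4^4,\qquad \|KZ\|_{2,2}\lesssim|g|_4\,\|Z\|_{4,32}. \tag{15}$$

*Proof.* Let $E_{ef}$ be the event that $R_e,R_e^f,R_f,R_f^e$ are all at most $|e-f|/4$. Its complement satisfies $\|\mathbf 1_{E_{ef}^c}\|_8\lesssim\gamma(e,f)$.

On $E_{ef}$, we have $\pi^f=\pi$ and $\pi^{ef}=\pi^e$ throughout the ball of radius $|e-f|/4$ around $e$. This ball contains both $S_e$ and $S_e^f$. Hence $L_e^f=L_e$ and $\beta_e^f=\beta_e$.

Still on $E_{ef}$, apply (8) to the edge $f$. For $|e'-e|\le R_e$ we get
$$\partial_f\nabla\psi(e')=-p_fT(e',f),\qquad \partial_fT(e,e)=-\tau_fT(e,f)^2,$$
$$\partial_fV(e)=\langle g,\partial_fT(\cdot,e)\rangle=T\ell_f(e).$$
Since $\partial_f\tau_e=-\tau_e\tau_e^f\,\partial_fT(e,e)$, it follows that
$$\partial_fp_e=-\tau_ep_fT(e,f)+\tau_e\tau_fp_e^f\,T(e,f)^2.$$
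Applying $\partial_f$ to (11) now gives
$$K(e,f)=-p_f\,T\ell_e(f)-p_e\,T\ell_f(e)+\mathcal R(e,f), \tag{16}$$
where, on $E_{ef}$,
$$\mathcal R(e,f)=-\tau_e\tau_fp_e^f\,T(e,f)^2V(e)-(\partial_fp_e)\,T\ell_f(e). \tag{17}$$
Off $E_{ef}$, including the case $e=f$, we take (16) as the definition of $\mathcal R$.

Let $G=G_{64}$, so that $|G|_4\lesssim|g|_4$. By (6), stationarity and Young's inequality, there is an even function $t\in\ell^2(\mathbb Z^d)$ with $|t|_2\lesssim1$ such that $t_{ef}:=t(\underline e-\underline f)$ satisfies
$$t_{ef}\ge\gamma(e,f)^{1/2}+\sum_{e'}\gamma(e,e')\|T(e',f)\|_{64}.$$
By (12), $\|T\ell_e(f)\|_{32}\lesssim t_{ef}G(e)$.

On $E_{ef}$ we estimate $\mathcal R$ by (17) and Hölder's inequality. Off $E_{ef}$ we use that $K(e,f)$ and both main terms of (16) have $L^8$ norm at most $C(G(e)+G(f))$. For $K$ this holds because $\|K(e,f)\|_8\le2\|\partial_eF\|_8$. Together these give
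$$\|\mathcal R(e,f)\|_4\lesssim t_{ef}^2\,(G(e)+G(f)),\qquad \|K(e,f)\|_4\lesssim t_{ef}\,(G(e)+G(f)).$$
Since $t^2\in\ell^1$, the inequalities of Young and Hölder give the first bound in (15), and also $\|\mathcal RZ\|_{2,2}\lesssim|G|_4\|Z\|_{4,4}$.

The main terms of (16), multiplied by $Z_e$ and summed over $e$, equal
$$-p_f\,T\Big(\sum_eZ_e\ell_e\Big)(f)-\langle\ell_f,T(pZ)\rangle .$$
By Proposition 4 and (12), the $\|\cdot\|_{2,2}$ norm of the first term is at most
$$C\Big\|\sum_eZ_e\ell_e\Big\|_{2,16}\lesssim|G|_4\|Z\|_{4,32}.$$
That of the second is at most $C|G|_4\|T(pZ)\|_{4,4}\lesssim|G|_4\|Z\|_{4,32}$. ∎

## 5. Normal approximation

**Proposition 7.** For every deterministic $g\in\ell^2$ with $F(g)\ne0$,
$$d_W(F(g))+d_K(F(g))\lesssim\frac{|g|_4^2}{\operatorname{Var}F(g)}.$$

We follow Chatterjee's form of Stein's method [Ch]. For the Kolmogorov distance we use a monotonicity argument of Shao and Zhang [SZ].

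*Proof.* By approximation and scaling, we may assume that $g$ is finitely supported and that $F=F(g)$ has variance one. Put
$$X_e=\partial_eF,\quad Y_e=\mathcal N_eX_e,\quad \Gamma=\tfrac12\sum_e\mathbb E[X_eY_e\mid a],\quad u_e=\mathbb E\big[X_e\,|Y_e|\ \big|\ a\big].$$
By (13), both $\Gamma$ and $\sum_eu_e$ converge in $L^2$. By (3), $\mathbb E\Gamma=1$. Exchanging $a_e$ and $a_e'$ changes the signs of both $X_e$ and $Y_e$.

*Step 1: Stein's equation.* Let $h$ be 1-Lipschitz, or let $h=\mathbf 1_{(-\infty,z]}$. Let $\varphi$ be the standard solution of $\varphi'(x)-x\varphi(x)=h(x)-\mathbb Eh(N)$. By [CGS, Lemmas 2.3 and 2.4], $|\varphi'|\le1$. In the first case $|\varphi''|\le2$. In the second, $x\varphi(x)$ is increasing and bounded by 1 in absolute value.

Take $m(x)=2x$ in the first case and $m(x)=x\varphi(x)+\mathbf 1_{x>z}$ in the second. Then $m$ is nondecreasing, $\|m(F)\|_2\le2$, and $|\varphi'(x)-\varphi'(y)|\le|m(x)-m(y)|$. Therefore
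$$|\partial_e\varphi(F)-\varphi'(F)X_e|\le X_e\,\partial_em(F).$$
By (3) and the exchange symmetry,
$$\big|\mathbb E[F\varphi(F)]-\mathbb E[\varphi'(F)\Gamma]\big|\le\tfrac12\sum_e\mathbb E\big[\partial_em(F)\,X_e|Y_e|\big]=-\mathbb E\Big[m(F)\sum_eu_e\Big].$$
Both distances are thus at most $(\operatorname{Var}\Gamma)^{1/2}+2\|\sum_eu_e\|_2$.

*Step 2: differences of $Y$.* Put $\tilde K(e,f)=\partial_fY_e$ for $e\neq f$, and $\tilde K(e,e)=0$. Let $(\iota_e)$ be independent Bernoulli variables of parameter $s$. Let $a^{(s)}$ keep $a_e$ when $\iota_e=1$ and use a fresh copy otherwise. Let $K^{(s)}$ be $K$ evaluated at $(a^{(s)},a')$. The definition of $\mathcal N_e$ gives
$$\tilde K(e,f)=\int_0^1\mathbb E\big[\iota_e\iota_fK^{(s)}(e,f)\ \big|\ a,a'\big]\frac{ds}s .$$
Conditioning on $\iota_e=\iota_f=1$ shows that $\|\tilde K(e,f)\|_4\le\|K(e,f)\|_4$.

For a finite set $A$ of edges, the conditional Cauchy–Schwarz inequality, applied to the factor $\iota_f$, and (15) give
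$$\Big\|\sum_{e\in A}X_e\tilde K(e,\cdot)\Big\|_{2,2}\le\int_0^1\|K^{(s)}(\iota X\mathbf 1_A)\|_{2,2}\,\frac{ds}{\sqrt s}\lesssim|g|_4^2. \tag{18}$$

*Step 3: the variance of $\Gamma$.* Restrict the sum defining $\Gamma$ to $e\in A$, and apply $\partial_f$. The term $e=f$ has $L^2$ norm at most $\|X_f\|_4^2$. The other terms add up to a conditional expectation of
$$\tfrac12\sum_{e\in A}\big(K(e,f)Y_e+X_e\tilde K(e,f)+K(e,f)\tilde K(e,f)\big). \tag{19}$$
As a field indexed by $f$, each of the three sums has $\|\cdot\|_{2,2}$ norm at most $C|g|_4^2$. This follows from the second bound in (15), from (18), and from the first bound in (15), respectively. Applying (2) and letting $A$ exhaust the edges gives $\operatorname{Var}\Gamma\lesssim|g|_4^4$.

*Step 4: the sum of the $u_e$.* Let $\Pi_e$ be the identity minus integration over $a_e$. These are commuting orthogonal projections, and the exchange symmetry gives $\Pi_eu_e=u_e$. Hence $\mathbb E[u_eu_f]=\mathbb E[\Pi_fu_e\,\Pi_eu_f]$, so
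$$\Big\|\sum_eu_e\Big\|_2^2\le\sum_{e,f}\|\Pi_fu_e\|_2^2.$$
We have $\|u_e\|_2\le\|X_e\|_4^2$. For $f\ne e$,
$$\|\Pi_fu_e\|_2\le\|\partial_f(X_e|Y_e|)\|_2\le2\|X_e\|_4\|K(e,f)\|_4.$$
By (13), (15) and Cauchy–Schwarz, the double sum is at most $C|g|_4^4$. ∎

## 6. The variance

Now $\psi$ is again vector-valued. For a $d\times d$ matrix $S$ define
$$M_e[S]=\tau_e\,\nabla\psi(e)\cdot S\,\nabla\psi(e),\qquad 
Q[S]=\tfrac12\sum_{e:\,\underline e=0}\mathbb E\big[M_e[S]\,\mathcal N_eM_e[S]\big].$$

**Lemma 8.** The form $Q$ is nonnegative, depends only on $S+S^{\mathsf T}$, and is invariant under conjugation by signed permutation matrices. If $S$ is symmetric, positive semidefinite and nonzero, then $Q[S]>0$.

*Proof.* The first two properties are immediate. If $\beta_e\ne0$, both endpoints of $e$ lie in $\mathcal C$. So $M_e$ depends neither on the tie-breaking rule in $\pi$ nor on the orientation of $e$. Lattice symmetry gives the invariance.

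For the last claim, choose $\xi\ne0$ with $S\ge\xi\otimes\xi$. The function $\xi\cdot\psi$ is not constant. Hence, with positive probability, some edge $e$ based at $0$ has $b_e>0$ and $\xi\cdot\nabla\psi(e)\ne0$. Such an edge carries current, so it is in Case I. Also $a_e'\ne a_e$ with positive conditional probability. Thus $M_e[S]$ is not almost surely zero, and $\mathcal N_e$ is positive and injective. ∎

**Proposition 9.** Let each component of $g=(g^1,\dots,g^d)$ lie in the $\ell^2$ closure of the gradients of finitely supported functions. View $g(x)$ as a matrix. For every $\varepsilon\le1/2$,
$$\Big|\,\|F(g)\|_2-\bar a^{-1}\Big(\sum_xQ[g(x)]\Big)^{1/2}\Big|\lesssim\mathcal E:=\mu_\varepsilon|\nabla^*g|_2+\varepsilon|g|_2 .$$

*Proof.* We use the classical two-scale expansion with a flux corrector. By continuity, we may assume $g=\bar a\nabla\bar v$ with $\bar v$ finitely supported.

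Let $\mathsf G=(\varepsilon^2+\Lambda)^{-1}$ and $j^l=J^l-\bar a\mathbf e_l$. Define the stationary fields
$$\chi^\varepsilon=\mathsf G\nabla^*(\nabla\chi),\qquad \Sigma^l_{ik}=\mathsf G(\nabla_kj^l_i-\nabla_ij^l_k).$$
Since $\nabla^*j^l=0$, they satisfy
$$\nabla\chi-\nabla\chi^\varepsilon=\varepsilon^2\mathsf G\nabla\chi,\qquad j_i^l=\sum_k\nabla_k^*\Sigma^l_{ik}+\varepsilon^2\mathsf Gj_i^l .$$
Plancherel's theorem gives $|\nabla\mathsf G\delta_0|_2\lesssim\mu_\varepsilon$ and $|\varepsilon^2\mathsf G\delta_0|_2\lesssim\varepsilon$. By (13), at every point,
$$\|\chi^\varepsilon\|_q+\|\Sigma\|_q\lesssim\mu_\varepsilon,\qquad\|\nabla\chi-\nabla\chi^\varepsilon\|_q+\|\varepsilon^2\mathsf Gj\|_q\lesssim\varepsilon. \tag{20}$$

Fix one component $v$ of $\bar v$. Put
$$z=v+\sum_l\chi_l^\varepsilon\nabla_lv,\qquad W(e)=\sum_l\nabla_lv(\underline e)\nabla\psi_l(e).$$
The discrete product rule gives $\nabla z=W+r_1$, where
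$$(r_1)_i=\sum_l\big[\chi_l^\varepsilon(\cdot+\mathbf e_i)\nabla_i\nabla_lv+\nabla_i(\chi_l^\varepsilon-\chi_l)\nabla_lv\big].$$
It also gives $bW=\bar a\nabla v+r_2+r_3$, where
$$(r_2)_i=\sum_l\Big[(\varepsilon^2\mathsf Gj_i^l)\nabla_lv-\sum_k\Sigma_{ik}^l(\cdot-\mathbf e_k)\nabla_k^*\nabla_lv\Big],\qquad (r_3)_i=\sum_{k,l}\nabla_k^*(\Sigma^l_{ik}\nabla_lv).$$
Since $|\nabla\nabla v|_2=|\Lambda v|_2$, (20) yields $\|r_1\|_{2,q}+\|r_2\|_{2,q}\lesssim\mathcal E$. The field $r_3$ is finitely supported, and it is divergence-free because $\Sigma^l$ is antisymmetric. Thus $Tr_3=0$.

By (4), $T(b\nabla z)=\nabla(z\circ\pi)$. This equals $\nabla z$ on edges with both endpoints in $\mathcal C$. On such edges, and in particular wherever $\tau_e\ne0$,
$$T(\bar a\nabla v)=W+r_1-T(br_1+r_2).$$
By Proposition 4, the last two terms have $\|\cdot\|_{2,4}$ norm at most $C\mathcal E$.

The remaining term in (11) is, in each coordinate,
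$$\langle g,L_e\nabla\psi\rangle=\sum_{x\in S_e}\nabla^*g(x)\,\zeta_{\nabla\psi}(x).$$
Since $R_e$ and $\nabla\psi$ have all moments, its $\|\cdot\|_{2,2}$ norm is at most $C|\nabla^*g|_2$. Summing (11) over the coordinates gives
$$\sum_e\big\|\partial_eF(g)+\bar a^{-1}M_e[g(\underline e)]\big\|_2^2\lesssim\mathcal E^2.$$
The expression $(\frac12\sum_e\mathbb E[X_e\mathcal N_eX_e])^{1/2}$ is a norm bounded by $\|X\|_{2,2}$. The claim follows from its triangle inequality, (3) and stationarity. ∎

## 7. Proofs of Theorems 1, 2(a) and 3

Put
$$\rho_\varepsilon(x)=\varepsilon^{1-d/2}\int_{\varepsilon(x+[0,1)^d)}\eta,\qquad g_\varepsilon=\nabla\Lambda^{-1}\rho_\varepsilon.$$
By (14), $\Phi_\varepsilon(\eta)=F(g_\varepsilon)$. Also $|\nabla^*g_\varepsilon|_2=|\rho_\varepsilon|_2\le\varepsilon\|\eta\|_{L^2}$.

### Proof of Theorem 2(a)

For $k\in[-\pi/\varepsilon,\pi/\varepsilon]^d$, Poisson summation gives
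$$\varepsilon^{d/2-1}\hat\rho_\varepsilon(\varepsilon k)=\sum_{n\in\mathbb Z^d}\hat\eta\Big(k+\frac{2\pi n}\varepsilon\Big)\prod_l\frac{e^{i\varepsilon k_l}-1}{i(\varepsilon k_l+2\pi n_l)}=\hat\eta(k)+O\Big(\frac{\varepsilon|k|}{(1+|k|)^{2d}}\Big).$$
The vector $\kappa_l=(e^{i\varepsilon k_l}-1)/\varepsilon$ satisfies $|\kappa|\gtrsim|k|$ and
$$\Big|\frac{\kappa}{|\kappa|^2}-\frac{ik}{|k|^2}\Big|=\frac{|\kappa-ik|}{|\kappa||k|}\lesssim\varepsilon.$$
Therefore
$$\varepsilon^{d/2}\hat g_\varepsilon(\varepsilon k)=\hat\eta(k)\otimes\frac{ik}{|k|^2}+O\big(\varepsilon(1+|k|)^{-2d}\big). \tag{21}$$

Plancherel's theorem and Fourier inversion give $|g_\varepsilon|_2\lesssim1$ and $|g_\varepsilon|_\infty\lesssim\varepsilon^{d/2}$, hence $|g_\varepsilon|_4^2\lesssim\varepsilon^{d/2}$. They also give
$$\bar a^{-1}\Big(\sum_xQ[g_\varepsilon(x)]\Big)^{1/2}=\sigma(\eta)+O(\varepsilon).$$
Propositions 7 and 9 complete the proof. ∎

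For $d\ge3$, the same proof covers the point-sampled sums of [MN], where $\rho_\varepsilon(x)=\varepsilon^{1+d/2}\eta(\varepsilon x)$. The error in (21) is then multiplied by at most $1+|k|^{-1}$, which is locally square-integrable.

### Proof of Theorem 1

**Marginals.** By Theorem 2(a), $\Phi_\varepsilon(\eta)$ converges in law to $\sigma(\eta)N$ for every $\eta$. By linearity, all finite-dimensional distributions converge.

The field $\xi\cdot\Psi$ has spectral density $\bar a^{-2}Q[\xi\otimes k]/|k|^4$. By Lemma 8, the nonnegative quadratic form $k\mapsto Q[\xi\otimes k]$ is positive at $k=\xi$, hence almost everywhere. This proves $\sigma(\xi\eta_0)>0$.

**Tightness of $\Phi_\varepsilon$.** Write $\eta_{y,r}=r^{-d}\eta((\cdot-y)/r)$. By the criterion of [FM], tightness in $C^\alpha_{\rm loc}$ for all $\alpha<1-d/2$ follows from the bounds
$$\|\Phi_\varepsilon(\eta_{y,r})\|_q\lesssim r^{\beta}\qquad(q<\infty,\ \beta<1-d/2). \tag{22}$$
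These are required for each continuous compactly supported $\eta$, uniformly in $\varepsilon$, in $r\le1$, and in $y$ in a compact set. For $d=2$, our convention replaces $\eta_{y,r}$ by $\eta_{y,r}-\omega\int\eta$.

Now $|g_\varepsilon|_2$ is the supremum of $\sum\rho_\varepsilon\cdot u$ over finitely supported $u$ with $|\nabla u|_2\le1$. For $d\ge3$, the discrete Sobolev inequality gives $|g_\varepsilon|_2\lesssim|\rho_\varepsilon|_s\le\|\eta\|_{L^s}$ with $s=2d/(d+2)$. For $d=2$ and $\eta$ of mean zero supported in a fixed cube, the Sobolev–Poincaré inequality gives $|g_\varepsilon|_2\lesssim\|\eta\|_{L^s}$ for every $s>1$. Since $\|\eta_{y,r}\|_{L^s}\lesssim r^{d/s-d}$, (22) follows from (13).

**Restriction to the cluster.** Put $\vartheta=\mathbf 1_{\mathcal C}-\theta$. Since $|\partial_e\vartheta(x)|\le\mathbf 1_{x\in S_e}$, (2) gives, for deterministic $c$,
$$\Big\|\sum_xc(x)\vartheta(x)\Big\|_q\lesssim|c|_2. \tag{23}$$

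Let $\rho$ and $h$ be deterministic and finitely supported, and let $H=\sum_x\rho(x)\vartheta(x)F(h(\cdot-x))$. Then
$$\partial_eH=\sum_x\rho(x)\,\partial_e\vartheta(x)\,F(h(\cdot-x))^e+\langle g,\partial_e\nabla\psi\rangle,\qquad g=\sum_x\rho(x)\vartheta(x)h(\cdot-x).$$
By (23), $\|g\|_{2,q}\lesssim|\rho|_2|h|_2$ for all $q$. We bound the first term using (13) and the moments of $R_e$, and the second using (12). Then (2) gives
$$\|H-\mathbb EH\|_q\lesssim|\rho|_2|h|_2. \tag{24}$$
By continuity, (24) holds for all $h\in\ell^2$.

Let $\mathcal D_\varepsilon(\eta)=\Phi_\varepsilon^{\mathcal C}(\eta)-\theta\Phi_\varepsilon(\eta)$. For $d\ge3$,
$$\mathcal D_\varepsilon(\eta)=\sum_x\rho_\varepsilon\cdot\big(\vartheta\chi-\mathbb E[\vartheta\chi]-c_0\vartheta\big).$$
So (23) and (24) give
$$\|\mathcal D_\varepsilon(\eta)\|_q\lesssim|\rho_\varepsilon|_2\le\min\big(\varepsilon\|\eta\|_{L^2},\|\eta\|_{L^{2d/(d+2)}}\big).$$
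Thus $\mathcal D_\varepsilon(\eta)\to0$, and $\mathcal D_\varepsilon$ satisfies (22).

For $d=2$, we have $\mathcal D_\varepsilon(\eta)=\sum\vartheta\rho_\varepsilon\cdot\chi$, where $\rho_\varepsilon$ has zero sum and is supported in $B_{C/\varepsilon}$. Write $\chi=\chi^\varepsilon+\tilde\chi$. The part involving $\chi^\varepsilon$ has mean zero by stationarity. By (24), its $L^q$ norm is at most $C\varepsilon\mu_\varepsilon\|\eta\|_{L^2}$.

By (20) and $\chi(0)=0$, we have $\|\nabla\tilde\chi\|_q\lesssim\varepsilon$ and $\|\tilde\chi\|_q+\|\chi\|_q\lesssim\mu_\varepsilon$ throughout $B_{C/\varepsilon}$. By (23), partial sums of $\vartheta\rho_\varepsilon$ along a row have $L^q$ norm at most $C\varepsilon^{3/2}\|\eta\|_{L^\infty}$. Summation by parts in each of the $O(1/\varepsilon)$ rows bounds the part involving $\tilde\chi$ by $C\varepsilon^{1/2}\mu_\varepsilon\|\eta\|_{L^\infty}$. Together with the direct bound from $\|\chi\|_q\lesssim\mu_\varepsilon$, this gives
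$$\|\mathcal D_\varepsilon(\eta)\|_q\lesssim\mu_\varepsilon\min\big(\|\eta\|_{L^1},\ \varepsilon^{1/2}\|\eta\|_{L^\infty}\big).$$
Again $\mathcal D_\varepsilon(\eta)\to0$. Moreover $\mathcal D_\varepsilon$ satisfies (22), since $\mu_\varepsilon\min(1,\varepsilon^{1/2}r^{-2})\lesssim r^{-2t}$ for each $t\in(0,1]$.

In all dimensions, therefore, $\Phi^{\mathcal C}_\varepsilon\to\theta\Psi$.

**Conditioning.** By (13), resampling a fixed finite set of edges changes $\Phi_\varepsilon(\eta)$ by $O(|g_\varepsilon|_4)=o(1)$ in $L^2$. Hence $\Phi_\varepsilon(\eta)$ is asymptotically independent of every cylinder event. By approximation, it is asymptotically independent of $\{0\in\mathcal C\}$. Tightness and the convergence $\mathcal D_\varepsilon(\eta)\to0$ persist under conditioning on an event of positive probability. ∎

### Proof of Theorem 3

By the symmetries in Lemma 8, there are $q_1,q_2,q_3$, with $q_1\ge0$, such that
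$$Q[S]=q_1\sum_iS_{ii}^2+q_2\sum_{i\ne j}S_{ii}S_{jj}+q_3\sum_{i<j}(S_{ij}+S_{ji})^2.$$
Therefore
$$Q[\xi\otimes k]=\sum_i\big(q_3|\xi|^2+(q_1-q_3)\xi_i^2\big)k_i^2+(q_2+q_3)\sum_{i\ne j}\xi_i\xi_jk_ik_j .$$

Suppose $\xi\cdot\Psi$ is the GFF of $-\nabla\cdot B\nabla$. Comparing spectral densities gives $Q[\xi\otimes k]\,(k\cdot Bk)=\bar a^2|k|^4$. The polynomial $|k|^2$ is irreducible over $\mathbb R$, so $Q[\xi\otimes k]$ is a multiple of $|k|^2$.

The hypothesis on $\xi$ then forces $q_1=q_3=-q_2$. It follows that
$$Q[\mathrm{Id}]=dq_1+d(d-1)q_2=d(2-d)q_1\le0,$$
which contradicts Lemma 8. ∎

## 8. Proof of Theorem 2(b)

Let $a_e=1-\delta\nu_e$, where the $\nu_e$ are i.i.d. Bernoulli variables of parameter $1/3$ and $0<\delta\le1/2$. All earlier constants are uniform in $\delta$, since we may take $\lambda=1/2$ and $\mathfrak p=1$. In this model $L_e=0$ and $\tau_e=-\delta(\nu_e'-\nu_e)+O(\delta^2)$. By (2) and (11), $\|\nabla\chi\|_q\lesssim\delta$.

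**Comparison with an independent sum.** Let $g$ be the gradient of a finitely supported function. Put
$$H=\delta^{-1}\langle g,\nabla\chi_1\rangle,\qquad H_0=\sum_{e\parallel\mathbf e_1}g(e)\big(\nu_e-\tfrac13\big).$$
Since $T(ag)=g$, we have $Tg-g=\delta\,T(\nu g)$. So (11) and Proposition 4 give
$$\|\partial(H-H_0)\|_{r,q}\lesssim\delta|g|_r,\qquad\|H-H_0\|_2\lesssim\delta|g|_2. \tag{25}$$

In this model (16) and (17) hold for all $e\neq f$, with no exceptional event. Each of their terms contains at least two factors $\tau$. Hence the bounds of Proposition 6 apply to the second differences of $H$ with $\delta|g|_4$ in place of $|g|_4$. The off-diagonal second differences of $H_0$ vanish.

Let $\Gamma$ and $\Gamma_0$ be the variables of §5 associated with $H$ and $H_0$. Apply Step 3 of §5 to $\Gamma-\Gamma_0$. The terms (19) gain a factor $\delta$ by the preceding paragraph, and the diagonal terms gain one by (25). Thus
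$$\operatorname{Var}(\Gamma-\Gamma_0)\lesssim\delta^2|g|_4^4,\qquad\operatorname{Var}\Gamma_0\lesssim|g|_4^4. \tag{26}$$

Take $\varphi(x)=e^{-x^2/2}$ and define
$$\mathcal S(H)=\mathbb E[H\varphi(H)]-\mathbb E[H^2]\,\mathbb E\varphi'(H)=(1+\mathbb EH^2)\,\mathbb E\big[He^{-H^2/2}\big].$$
The trapezoid rule gives
$$\partial_e\varphi(H)=\tfrac12\big(\varphi'(H)+\varphi'(H^e)\big)\partial_eH+O(|\partial_eH|^3).$$
By (3) and the exchange symmetry,
$$\mathcal S(H)=\operatorname{Cov}(\varphi'(H),\Gamma)+O(|g|_4^4),$$
and likewise for $H_0$. With (25) and (26), this gives
$$|\mathcal S(H)-\mathcal S(H_0)|\lesssim\delta(1+|g|_2)|g|_4^2+|g|_4^4. \tag{27}$$
By continuity, (25) and (27) extend to the $\ell^2$ closure of such gradients.

**Choice of test function.** Choose $U\in C_c^\infty$ with $\int(\partial_1U)^3\ne0$, and let $\eta=-(\Delta U)\mathbf e_1$. Take $g=g^1_\varepsilon$, so that $H=\Phi_\varepsilon(\eta)/\delta$.

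By (21), $\varepsilon^{-d/2}g(x)-\nabla U(\varepsilon x)\to0$ uniformly in $x$, and $|g|_2\lesssim1$. Hence
$$\varepsilon^{-d/2}\,\mathbb EH_0^3\to\tfrac2{27}\int(\partial_1U)^3\ne0.$$
By (21) and Plancherel's theorem, $\mathbb EH_0^2\to s^2:=\int(\partial_1U)^2$. So $H_0\to sN$ in law, by Lindeberg's theorem.

A Taylor expansion in each independent summand of $H_0$ gives
$$\mathcal S(H_0)=\tfrac12\,\mathbb EH_0^3\;\mathbb E\varphi''(H_0)+O(|g|_4^4).$$
Moreover $\mathbb E\varphi''(H_0)\to-(1+s^2)^{-3/2}\ne0$. Therefore $|\mathcal S(H_0)|\ge c_1\varepsilon^{d/2}$ for small $\varepsilon$, with $c_1>0$ independent of $\delta$.

Now fix $\delta$ small enough. By (27), $|\mathcal S(H)|\ge\frac12c_1\varepsilon^{d/2}$ for all small $\varepsilon$. By (25), $\|H\|_2$ stays bounded above and away from zero.

The function $xe^{-x^2/2}$ is odd, so it has mean zero under every centred Gaussian law. Its derivative is bounded and integrable. Hence $|\mathcal S(H)|\lesssim\min(d_W(H),d_K(H))$, which completes the proof. ∎
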